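\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\fn}{\mathfrak n}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Dcris}{D_{\rm cris}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Cohomological automorphic forms on $\GL_2$]
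{A degree two saving on average for multiplicities of cohomological automorphic forms on $\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field of degree $r\geq3$ which is not totally real. We prove that the space of cohomological cusp forms on $\GL_2$ over $F$, of fixed level and parallel weight $d$, has dimension $O(d^{r-2+\epsilon})$ on average over $d$. The best previous exponent was $r-1$, due to Fu. Our exponent is optimal for complex cubic fields and for quartic CM fields. The proof labels crystalline points by the exponents of a $p$-adic connection and counts the labels by the determinant method.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field of degree $r$ with ring of adeles $\A$. Fix a compact open subgroup $K_f\subset\GL_2(\A_f)$ and write $Z_\infty$ for the centre of $\GL_2(F\otimes\mathbb R)$. For an even integer $d\geq2$, let $S_d(K_f)$ be the space of cusp forms on
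\[\GL_2(F)\backslash\GL_2(\A)/K_fZ_\infty\]
which are cohomological of parallel weight $d$. By this we mean that the coefficient system is $\Sym^{d-2}$ at each of the $r$ embeddings of $F$.

The trivial bound for $\dim S_d(K_f)$ is $O(d^r)$, and this is the true order when $F$ is totally real \cite{Shi}. Our main result concerns the other fields.

\begin{theorem}\label{thmA}
Assume that $F$ is not totally real and that $r\geq3$. Then
\[\sum_{d\leq D}\dim_{\C}S_d(K_f)\ll_{\epsilon,K_f}D^{r-1+\epsilon}.\]
In particular, for $0<\delta<1$ we have $\dim_{\C}S_d(K_f)\leq d^{r-2+\delta}$ for all but $O(D^{1-\delta+\epsilon})$ of the weights $d\leq D$.
\end{theorem}

Let us compare this with earlier results. For $F$ not totally real, Marshall \cite{Ma12} proved that $\dim S_d(K_f)\ll d^{r-1/3+\epsilon}$, and Hu \cite{Hu} lowered the exponent to $r-1/2+\epsilon$. Fu \cite{Fu} then obtained
\begin{equation}\label{eq-Fu}
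\dim_{\C}S_d(K_f)\ll d^{r-1},
\end{equation}
which gives $O(D^r)$ for the sum above. Theorem \ref{thmA} says that, up to $D^\epsilon$, the whole sum satisfies the bound \eqref{eq-Fu} for its last term. For imaginary quadratic fields \eqref{eq-Fu} is attained by base change \cite{FGT}, so the hypothesis $r\geq3$ is necessary.

Theorem \ref{thmA} is sharp up to $\epsilon$ in two cases. If $F$ is a complex cubic field, base change from $\Q$ \cite{JPSS} gives $\dim S_d(K_f)\gg d$ for large $d$. If $F$ is quartic with a real quadratic subfield, quadratic base change gives $\dim S_d(K_f)\gg d^2$.

In general one expects that nearly all forms come from base change \cite{Ma10}. This would give $\dim S_d(K_f)\ll d^{[F_0:\Q]}$ for every $d$, where $F_0$ is the maximal totally real subfield. We fall short of this statement in two ways. We reach the exponent $[F_0:\Q]$ only for the fields just listed, and we do not improve \eqref{eq-Fu} for every individual weight.

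\medskip

The proofs in \cite{Ma12,Hu,Fu} start from the fact that completed homology is a torsion module over an Iwasawa algebra, and bound the multiplicity of an algebraic representation in such a module. For a general torsion module \eqref{eq-Fu} is best possible. We follow \cite{Hu} in using the action of $\GL_2(\Q_p)^r$ and the theory of Pa\v{s}k\=unas, which turns cusp forms into crystalline points of a family of representations of $G_{\Q_p}$. No Galois representations over $F$ are needed. Our main work is to study such points.

Let $Y$ be a smooth analytic space over a finite extension of $\Q_p$. Let $\rho_1,\dots,\rho_r$ be families over $Y$ of two-dimensional representations of $G_{\Q_p}$ with constant determinants. Assume that there is $\mu\in\cO(Y)$ such that the Sen polynomial of every $\rho_i$ has discriminant $\mu^2$. We call $y\in Y(\overline{\Q}_p)$ an \emph{isolated crystalline point} if:
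\begin{enumerate}
\item[(a)] each $\rho_{i,y}$ is absolutely irreducible and crystalline, and the ratio of its Frobenius eigenvalues is not $p^{\pm1}$;
\item[(b)] $d\mu$ does not vanish at $y$;
\item[(c)] for each $i$, the point $y$ is isolated among the points $y'$ such that $\mu(y')=\mu(y)$ and $\rho_{l,y'}$ is crystalline for all $l\neq i$.
\end{enumerate}
At such a point $\mu(y)$ is an integer. In the application, (c) comes from the hypothesis that $F$ is not totally real.

\begin{theorem}\label{thmB}
Assume $r\geq3$. Let $\Sigma$ be a set of isolated crystalline points contained in a compact subset of $Y$, and let $\Sigma(W)$ consist of those with $-W\leq\mu(y)\leq W$. There is a space of functions on $\Sigma(W)$, of dimension $\ll_\epsilon W^{r-1+\epsilon}$, which approximates to within $p^{-W}$ every analytic function bounded by $1$ on $Y$.
\end{theorem}

Theorem \ref{thmA} follows, because too many cusp forms would make a non-zero determinant of Hecke eigenvalues too divisible by $p$.

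To prove Theorem \ref{thmB} we first show that $\dim Y\leq r$; only the case of equality is difficult. The $(\varphi,\Gamma)$-module of $\rho_i$ gives a connection on an annulus. In \S\S\ref{sec-conn}--\ref{sec-fam} we attach to it an exponent $h_i$, which is an integer of size $O(W)$ at the points of $\Sigma(W)$. The construction adapts the theory of $p$-adic exponents \cite{CM} to families, by an iteration modelled on the one for quasi-periodic equations in \cite{El}. We must then count integer points on the hypersurface parametrized by $(\mu,h_1,\dots,h_r)$.

The key computation, in \S\ref{sec-key}, shows that $h_i$ has a conical singularity at every point of $\Sigma$. Apart from a harmless case, this prevents the hypersurface from being algebraic, so that the method of Bombieri and Pila \cite{BP} saves a factor $W^{1-\epsilon}$. Since the $h_i$ are not analytic, we also need a substitute for analytic continuation. It comes from rapid approximation by meromorphic functions, an idea due to Gonchar \cite{Go} in complex analysis.

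\subsubsection*{Notation}
The prime $p$ is at least $7$, $|p|=1/p$, and logarithms of real numbers are to base $p$. The \emph{size} of an integer is its ordinary absolute value. Analytic spaces are in the sense of Berkovich, and smooth spaces have no boundary. We usually extend scalars to $\C_p$ without comment. Reduced affinoids carry the supremum norm.

\section{Connections on annuli}\label{sec-conn}

Let $U$ be a reduced affinoid. For $w\geq0$ let $\cH_w$ be the ring of series $f=\sum_{l\in\Z}f_lT^l$ over $\cO(U)$ which converge for $p^{-w}\leq|T|\leq p^w$. Put
\[\|f\|_w=\max_l\|f_l\|p^{w|l|},\qquad\langle f\rangle=f_0,\qquad\theta=T\,d/dT.\]
Here and below, $|l|$ is the size of $l$ when $l$ is an exponent of $T$. We use the same notation after specializing at a point of $U$.

\begin{definition}
Let $c\geq1$ and $w\geq1000pc$. A connection $\theta+A$ with $A\in\mathfrak{sl}_2(\cH_w)$ has \emph{type $(c,w)$} if $\bar A=\langle A\rangle$ and $q=-4\det\bar A$ satisfy
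\[\|\bar A\|\leq p^c,\qquad\|q\|\leq1,\qquad\|A-\bar A\|_w\leq p^{-w}.\]
It is \emph{trivial with growth $D\geq 1$} at a point $y$ if the kernel of $\theta+\ad A$ on $\mathfrak{sl}_2(\cH_w)$ at $y$ has dimension $3$ and its elements satisfy $\|X\|_w\leq p^{Dw}\|X\|_0$.
\end{definition}

Fix a connection of type $(c,w)$. We write $b$ for a square root of $q$, so that $\ad\bar A$ has eigenvalues $0,\pm b$. We write $\delta(y)$ for the distance from $b(y)$ to $\Z$. Where $b\neq0$, the matrix $E=\frac12+\bar A/b$ is an idempotent and $\ad\bar A=b\ad E$.

\subsection{Exponents}

\begin{lemma}\label{lem-gauge}
Let $\pr$ be a projector on $M_2(\cH_w)$ which commutes with $\cL_0=\theta+\ad\bar A$ and whose kernel is a bimodule over its image. Assume that $\cL_0$ is invertible on $\ker(\pr)$, and that $\pr$ and this inverse have norm at most $p^{w/20}$. Then there are $Z\in\ker(\pr)$ and $R\in\mathrm{im}(\pr)$, of norm at most $p^{-9w/10}$, such that
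\[(1+Z)^{-1}(\theta+A)(1+Z)=\theta+\bar A+R.\]
\end{lemma}

\begin{proof}
Put $A'=A-\bar A$. The identity is equivalent to
\[R=\pr(A'(1+Z)),\qquad Z=\cL_0^{-1}\big(ZR-(1-\pr)(A'(1+Z))\big).\]
The right side of the second equation is a contraction of the ball $\|Z\|_w\leq p^{-9w/10}$.
\end{proof}

\begin{lemma}\label{lem-exp}
Let $\xi\in U$ satisfy $\delta(\xi)>p^{-\tau}$, where $c\leq\tau\leq w/100$. The following hold near $\xi$, on the double cover where $b$ is defined.
\begin{enumerate}
\item[(i)] The operator $\theta+\ad A$ is conjugate to $\mathrm{diag}(\theta+\beta,\theta,\theta-\beta)$ with $\|\beta-b\|_w\leq p^{-w/2}$. The change of basis and its inverse have norm $p^{O(\tau)}$. The kernel is spanned by an element $Q$ with $Q^2=1$ and $\|Q\|_w\leq p^{O(\tau)}$.
\item[(ii)] The \emph{exponent} $h=\langle\beta\rangle$ satisfies $\partial h=\langle\tr(Q\,\partial A)\rangle$ for every derivation $\partial$ of the base.
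\end{enumerate}
The bound on $q$ is not needed here.
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{lem-gauge} to the projector onto the commutant of $E$. The two norms in question are at most $p^{2c+3\tau}$. We get $\ad(\bar A+R)=\beta\ad E$, and we take $Q=(1+Z)(2E-1)(1+Z)^{-1}$. The operators $\theta\pm\beta$ have inverses of norm at most $p^\tau$.

(ii) Write $\theta+A=g(\theta+A'')g^{-1}$ with $A''$ diagonal. Then
\[\partial A=g\,\partial A''g^{-1}-(\theta+\ad A)(\partial g\,g^{-1}).\]
Since $Q$ is horizontal, the last term contributes nothing to $\langle\tr(Q\,\partial A)\rangle$.
\end{proof}

\subsection{Descent}
We now treat the points where $b$ is close to an integer. The locus $U_1=\{\delta\leq1/p\}$ is the disjoint union of the Weierstrass domains $|q|\leq p^{-2}$ and $|q-n^2|\leq1/p$ for $1\leq n<p/2$. We call $n$ the \emph{digit} of the domain, with $n=0$ for the first one. If $n\neq0$, choose $b\equiv n$ and put $N=nE$ and $T^N=1-E+T^nE$. If $n=0$, put $N=0$ and $T^N=1$.

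The operator $\theta+\ad N$ has integer eigenvalues. Let $\pr$ be the projector onto the eigenvalues divisible by $p$. It has norm at most $p^{2c}$, and so does $\cL_0^{-1}$ on its kernel; for $n=0$ use $(\ad\bar A)^3=q\ad\bar A$. Apply Lemma \ref{lem-gauge} and conjugate by $T^N$. We get
\[\theta+\bar A-N+T^NRT^{-N},\]
whose matrix is a series in $T^p$. Take $T^p$ as the new variable, divide by $p$ and remove the trace. This defines a connection $\theta+A_1$ on $U_1$.

For $l\neq0$, the coefficient of $T^l$ in $A_1$ comes from coefficients of $R$ of index at least $p|l|/2$ in size. It therefore has norm at most $p^{1+2c-9w/10-wp|l|/2}$. The constant term is within $p^{1+2c-9w/10}$ of $p^{-1}(1-n/b)\bar A$, where $n/b$ means $0$ if $n=0$. Hence $A_1$ has type $(c+1,2w)$, and
\begin{equation}\label{eq-step}
|p^2q_1-(b-n)^2|\leq p^{-w/2}.
\end{equation}

Iterating, we obtain $U=U_0\supset U_1\supset\cdots$ and connections $\theta+A_m$ on $U_m$ of type $(c+m,w_m)$, where $w_m=2^mw$. We write $q_m,b_m,\delta_m,h_m$ for the associated functions, and $U_\infty=\bigcap U_m$. A point of $U_m$ has $m$ digits, and the points with given digits form a Weierstrass domain in $U$. The \emph{balanced digits} of an integer are its digits in base $p$ taken in $(-p/2,p/2)$.

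\begin{proposition}\label{prop-desc}
\begin{enumerate}
\item[(i)] Let $y\in U_m$ and $1\leq L\leq w_m/4$. Then $y\in U_{m+L}$ if and only if $\delta_m(y)\leq p^{-L}$. Suppose that $|b_m-j|\leq p^{-L}$ at $y$, for an integer $j$ of size less than $p^L/2$. Then the next $L$ digits of $y$ are the sizes of the balanced digits of $j$, and $|b_m-j-p^Lb_{m+L}|\leq p^{-w_m/4}$ for a suitable choice of $b_{m+L}$.
\item[(ii)] If $\theta+A$ is trivial with growth $D$ at $y$, then $y\in U_\infty$, and $|b_m(y)|\leq p^{-w_m}$ whenever $p^m\geq20D$. Every $b_m(y)$ is within $p^{-w_m/4}$ of an integer of size $O(D)$.
\item[(iii)] Let $\xi\in U_{m+1}$ have last digit $n$, and assume $\delta_m(\xi)>p^{-w_m/100}$. Then $h_m=\pm n\pm ph_{m+1}$ at $\xi$.
\item[(iv)] Let $x$ be a finite family of functions on $U$. Assume that for $L\geq1$ each coefficient of $A$ is within $p^{-L}$ of a polynomial of degree $O(L)$ in $x$. Then, on the part of $U_m$ with given digits, $q_m$ is within $p^{-w_m}$ of a polynomial of degree $p^{O(m^3)}$ in $x$, for $m\geq1$.
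\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \eqref{eq-step} we have $|b-n-pb_1|\leq p^{-w/4}$ for one choice of $b_1$. Now use induction on $L$.

(ii) Lemma \ref{lem-exp}(i) shows that $y\in U_1$. The operator $\cL_0+\ad R$ is invertible on $\ker(\pr)$, so the solutions descend to solutions for $A_1$. By induction $y\in U_\infty$.

Conjugation by $T^{\pm N}$ multiplies $\|\cdot\|_s$ by at most $p^{2c+ns}$. By convexity at level $0$ and then by induction, a solution $X$ at level $m$ satisfies
\[\log(\|X\|_s/\|X\|_0)\leq(Dp^{-m}+\tfrac12)s+4m(c+m),\qquad0\leq s\leq w_m.\]
If $p^m\geq20D$ and $s=w_m$, the right side is less than $w_m$. Thus $\|\langle X\rangle\|=\|X\|_0$, and $\langle X\rangle$ runs through all of $\mathfrak{sl}_2$. The constant term of the equation for $X$ gives $\|[\bar A_m,\langle X\rangle]\|\leq p^{-w_m}\|\langle X\rangle\|$. Hence $|b_m|\leq p^{-w_m}$, and the digits vanish from this level on. The last assertion follows from \eqref{eq-step} as in (i).

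(iii) We may assume $m=0$. By Lemma \ref{lem-exp}, each eigenline of $\ad Q$ has a generator whose norm is the same on all circles. The same is true at level $1$, and $Q_1$ pulls back to $\pm Q$. The two generators differ by a unit $f$ of $\cH_{2w/p}$, so $h=\pm ph_1+n'$, where $\pm n'=\langle\theta f/f\rangle$ is the degree of $f$. The bound for conjugation by $T^N$ shows that $n'$ has size at most $n+2pc/w<n+1$. Since $n'\equiv\pm n$ modulo $p$, we get $n'=\pm n$.

(iv) In one step, $R$ is a power series in $A-\bar A$. Its term of degree $k$ has norm at most $p^{-k}$. This term is a polynomial of degree $O(k)$ in the coefficients of $A$, with coefficients in $\Z_p[[q-n^2]]$. Truncating, we can express the coefficients of $A_1$ to within $p^{-L}$ by polynomials of degree $O(cL)$ over $p^{-1}\Z_p$. To evaluate these to within $p^{-L}$, it suffices to know the coefficients of $A$ to within $p^{-O(c^2L)}$. Over $m$ steps, each precision and each degree is therefore $p^{O(m^2)}$. The degrees multiply.
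\end{proof}

\section{Families of Galois representations}\label{sec-fam}

Let $\rho$ be a family of two-dimensional representations of $G_{\Q_p}$ over a smooth space $Y$. Locally on $Y$, its $(\varphi,\Gamma)$-module $\mathscr D$ is a vector bundle over an annulus $r_0\leq|T|<1$ \cite{BC,KL}. Let $t$ be the $p$-adic logarithm of $1+T$, and let $\nabla$ be the derivative of the action of $\Gamma$. Away from the zeros of $t$,
\[\cL=\frac{T}{(1+T)t}\nabla\]
is a connection over $\theta$. If $\rho_y$ is crystalline, then $\Dcris(\rho_y)\subset\mathscr D_y[1/t]$ is a full space of horizontal sections, with poles bounded by the Hodge--Tate weights \cite{Be}. These sections converge on the whole annulus, as one sees by applying the left inverse $\psi$ of $\varphi$.

\begin{proposition}\label{prop-chart}
Let $\xi\in Y$ be a limit of crystalline points and let $m$ be large. Near $\xi$, the connection $\cL$ can be brought to type $(c,w)$, with $c\ll m$ and $w\gg p^m/m$. The operations used are restriction to a subannulus, rescaling of $T$, change of basis, descent along $T\mapsto T^{p^m}$ and removal of the trace. The result is trivial with growth $O(D)$ at every crystalline point whose Hodge--Tate weights have size at most $D$.
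\end{proposition}

\begin{proof}
After shrinking $Y$, the bundle $\mathscr D$ has a basis over a closed annulus made of seven consecutive fundamental domains for $\varphi$.

We first bound the growth. Let $X$ be a non-zero element of $\C_p\otimes\ad^0\Dcris(\rho_y)$, and let $f(\sigma)$ be the logarithm of the norm of $t^{2D}X$ on the circle $|T|=p^\sigma$. The function $f$ is convex. The matrix of $\varphi$ and its inverse are bounded, and the eigenvalues of $\varphi$ on $\ad^0\Dcris$ have valuation $O(D)$. Consider the values of $f$ at $\sigma,p\sigma,p^2\sigma,p^3\sigma$. By the Cayley--Hamilton theorem, the value at either end exceeds the largest of the other three by at most $O(D)$. So the slopes of $f$ on the middle domain are $O(D)$. This gives the required growth after any fixed change of basis.

Choose an annulus without zeros of $t$ in the middle domain. Rescale $T$ so that $\cL=\theta+A$ with $A\in M_2(\cH_s)$, in a basis $e_1,e_2$. Let $G_n$ be the matrix with columns $\binom{\cL}{n}e_1$ and $\binom{\cL}{n}e_2$. Then $\binom{\cL}{n}=\sum_iG_i\binom{\theta}{n-i}$. The bound of Dwork and Robba \cite[IV.3]{DGS} gives $\|G_n\|_s\leq Cn$ for $n\geq1$ at every point where $\cL$ is trivial, with $C$ depending only on $\|A\|_s$. So this bound holds at $\xi$.

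Take $m'$ much larger than $m$, and shrink $Y$ so that $\|G_n\|_s\leq2Cn$ for $1\leq n\leq p^{m'}$. Splitting the product which defines $\binom{\cL}{n}$ into blocks of length $p^{m'}$, we see that its norm is at most $(2Cp^{m'+1})^{1+n/p^{m'}}$ for every $n$. The $n$-th Mahler coefficient of the characteristic function of $a+p^m\Z_p$ is divisible by $p^{\lfloor n/p^m\rfloor}$. We may therefore evaluate these functions at $\cL$. We obtain orthogonal idempotents $\pi_a$, for $a\in\Z/p^m$, of norm $p^{O(m)}$ and with sum $1$. They commute with $\cL$ and satisfy $\pi_aT=T\pi_{a-1}$.

Since $\sum_{a,a'}\det(\pi_ae_1,\pi_{a'}e_2)=1$, one of these determinants has norm at least $1$ at $\xi$ on the unit circle. On the annulus of width $s/2$ the logarithm of its norm is $O(m)$, and so are the slopes. It thus has a dominant monomial on a subannulus of width $s'\gg1/m$. Shrink $Y$ and centre this subannulus on the unit circle. Then $\pi_ae_1,\pi_{a'}e_2$ is a basis in which the matrix of $\cL$ has norm $p^{O(m)}$. Its diagonal entries involve only exponents in $p^m\Z$, and its other entries only exponents in $\pm(a-a')+p^m\Z$.

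Choose representatives with $a-a'$ of size at most $p^m/2$. In the basis $T^{-a}\pi_ae_1$, $T^{-a'}\pi_{a'}e_2$ the matrix is a series in $T^{p^m}$, whose $l$-th coefficient has norm at most $p^{O(m)-s'p^m|l|/2}$. The solutions lie in the image of $\pi_0$, so they descend. We take $w=s'p^m/8$. Finally, Lemma \ref{lem-exp} gives $\delta\leq p^{-2}$ at the crystalline points, hence at $\xi$. So $|q|\leq1$ near $\xi$.
\end{proof}

\section{Key computation}\label{sec-key}

Let $\rho$ be a single representation satisfying condition (a) of the introduction. Let $R_\rho$ be its universal deformation ring in characteristic zero with fixed determinant, and let $I$ be the ideal of crystalline deformations. Let $\mu\in R_\rho$ be the difference of the Sen weights.

Fix an annulus without zeros of $t$. For a deformation over an Artinian ring, the connection on this annulus is a successive extension of trivial ones. Its adjoint is therefore isomorphic to $\theta+\ad C$, where $C$ is a constant nilpotent matrix of trace zero. The element $-4\det C$ is half the trace of $(\theta+\ad C)^2$ on its generalized kernel, so it is an invariant of the connection. Moving the annulus by $\varphi$ multiplies it by $p^2$. These elements define $\mathfrak q\in R_\rho$, up to a non-zero constant.

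\begin{proposition}\label{prop-key}
We have $\mathfrak q=\alpha\alpha'$ with $(\alpha,\alpha')=I$. Moreover, $I$ is the radical of $(\mu-\mu(\rho),\mathfrak q)$.
\end{proposition}

\begin{proof}
Put $\mathfrak g=\ad^0\Dcris(\rho)$. Its trace form $(\ ,\ )$ is preserved by $\varphi$. The plane $\Fil^0\mathfrak g$ is the orthogonal of a nilpotent element $\nu$. The Hodge line is not stable under $\varphi$, because $\rho$ is irreducible. Hence
\begin{equation}\label{eq-nu}
(\varphi\nu,\nu)\neq0.
\end{equation}
By (a), the operator $p\varphi-1$ is invertible on $\mathfrak g$, and $H^1_f=H^1_g$ for $\ad^0\rho$. The rings $R_\rho$ and $R_\rho/I$ are regular of dimensions $3$ and $1$. The dual exponential identifies the normal space $H^1/H^1_f$ with $\Fil^0\mathfrak g$ \cite{BK,Ka}. On this plane $d\mu$ is a linear form with kernel spanned by $\nu$.

For crystalline deformations $C=0$, so $\mathfrak q\in I^2$. It suffices to show that the quadratic term of $\mathfrak q$ is non-degenerate on $\Fil^0\mathfrak g$ and non-zero at $\nu$. The factorization then follows from Hensel's lemma.

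A first order deformation has operators $(1+\varepsilon a)\varphi$ and $\nabla+\varepsilon a'$, where $a,a'\in\ad^0\mathscr D$ and $\nabla a=\varphi a'-a'$. The meromorphic form $\eta=a'\,dt/t$ has values in $\mathfrak g$ and satisfies $\varphi\eta-\eta=da$. Let $C_n$ be its residue along an annulus between the circles through $\zeta_{p^n}-1$ and $\zeta_{p^{n+1}}-1$. On that annulus $C=\varepsilon C_n$. Since $\varphi$ has degree $p$, we have $C_n=p\varphi C_{n-1}$.

On the other hand, $C_n-C_{n-1}$ is the sum of the residues of $\eta$ at the points $\zeta-1$, where $\zeta$ has order $p^n$. The localization map at such a point acts on $\mathfrak g$ by $\varphi^{-n}$. It sends $a'$ to a Laurent series in $t$ whose constant term is the dual exponential $X$ of the deformation. Therefore
\[(p\varphi-1)C_{n-1}=(p-1)p^{n-1}\varphi^nX.\]
Up to a non-zero constant, the quadratic term of $\mathfrak q$ is thus
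\[X\longmapsto\big((p\varphi-1)^{-1}X,\,(p\varphi-1)^{-1}X\big).\]

The orthogonal of the plane $(p\varphi-1)^{-1}\Fil^0\mathfrak g$ is spanned by $(p\varphi^{-1}-1)\nu$. This vector has square $-2p(\varphi\nu,\nu)\neq0$, so the form is non-degenerate.

Finally put $s=\varphi+\varphi^{-1}$ and $\sigma=\tr(\varphi|\mathfrak g)-1$. Then $(s-2)(s-\sigma)=0$, which gives
\[(p^2+1-ps)^{-1}=c_0+c_1s,\qquad c_1=\frac{p}{(p-1)^2(p^2+1-p\sigma)}.\]
The value of the form at $\nu$ is $2c_1(\varphi\nu,\nu)$, and this is non-zero by \eqref{eq-nu}.
\end{proof}

We return to the setting of Theorem \ref{thmB}. For $y\in\Sigma$, let $\hat q_i\in\widehat{\cO}_{Y,y}$ be the pullback of $\mathfrak q$ by $\rho_i$.

\begin{corollary}\label{cor-key}
We have $\dim_yY\leq r$. If equality holds, then:
\begin{enumerate}
\item[(i)] for each $i$, the elements $\mu-\mu(y)$ and $\hat q_l$, $l\neq i$, form a system of parameters;
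\item[(ii)] the square roots of the $\hat q_i$ generate an extension of degree $2^r$ of the fraction field of $\widehat{\cO}_{Y,y}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The crystalline locus with given weights is a closed analytic subspace, compatibly with Artinian thickenings \cite{BC,Bel}. By (c) and Proposition \ref{prop-key}, the $r$ elements in (i) generate an ideal primary to the maximal ideal $\mathfrak m$. This proves the inequality and (i).

The ring $\widehat{\cO}_{Y,y}$ is factorial. Since $r\geq3$, part (i) shows that the $\hat q_i$ are pairwise coprime. It remains to see that none is a square. The two factors $\alpha,\alpha'$ of $\hat q_i$ generate an ideal containing $\mu-\mu(y)$ and $\hat q_i$, so they are coprime. If $\hat q_i$ were a square, both would lie in $\mathfrak m^2$. So would $\mu-\mu(y)$, contrary to (b).
\end{proof}

\begin{lemma}\label{lem-formal}
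Apply Proposition \ref{prop-chart} to $\rho_i$, and let $y\in\Sigma$ lie in the resulting neighbourhood. As $m\to\infty$, the Taylor series of $p^{2m}q_m$ at $y$ converges coefficientwise to a non-zero constant times $\hat q_i$.
\end{lemma}

\begin{proof}
A function bounded by $1$ on a ball varies by at most $p^{-2}$ on a ball $p^2$ times smaller. So $U_m$ contains a ball of radius $\gg p^{-2m}$ around $y$. For large $m$ the digits of $y$ vanish, and the step from $A_m$ to $A_{m+1}$ uses only a matrix $1+Z$ with $\|Z\|\leq p^{-9w_m/10}$. Modulo any power of $\mathfrak m$, the product of these matrices converges on the unit circle. It transforms the adjoint connection into $\theta+\ad C$, where $C=\lim p^m\bar A_m$ is nilpotent.
\end{proof}

\section{Main results}\label{sec-main}

We now prove Theorem \ref{thmB}. By compactness we may work near one point $\xi_0$ of the closure of $\Sigma$. Near $\xi_0$, the space $Y$ is isomorphic to an open subset of a smooth irreducible affine variety $\mathbf Y$ with \'etale coordinates $u$. Choose an embedding $x=(x_1,\dots,x_N)$ of $\mathbf Y$ such that $|x(\xi_0)|<1$ and
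\[U=\{|x|\leq1\}\subset\mathbf Y^{\rm an}\]
is small and connected. We may assume that $|\mu|\leq1$ on an affinoid neighbourhood $U'$ of $U$, and that the $r$ connections have a common type $(c,w)$ there. We may also assume that $|x|\leq p^{-\gamma}$ on $\Sigma$, for some $\gamma>0$. All these data can be defined over a finite extension of $\Q_p$.

A function bounded by $1$ on $U'$ is, on $U$, within $p^{-W}$ of a polynomial of degree $O(W)$. This proves the theorem if $\dim Y<r$. By Corollary \ref{cor-key}, we assume from now on that $\dim Y=r$.

We add an index $i$ to the objects attached to $\rho_i$, and put $U_m=\bigcap_iU_{i,m}$. There is $M_0\geq1$ such that translations of $u$ of norm at most $p^{-M_0}$ lift to automorphisms of $U$ and $U'$. Let $M\geq M_0$, and let $y$ be a point of $U$ with values in a complete algebraically closed field. We get a polydisc $B(y,M)$ of radius $p^{-M}$ around $y$. Let $\xi(y,M)\in U$ be the image of its Gauss point.

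The point $\xi(y,M)$ depends continuously on $M$ and on the image of $y$ in $U$. So the set $U[M]$ of all $\xi(y,M)$ is compact and connected. No non-zero germ of a function vanishes at $\xi(y,M)$. The ball $B(y,M)$ lies in $U_{i,m}$ if and only if $\xi(y,M)$ does. As in Lemma \ref{lem-formal},
\begin{equation}\label{eq-ball}
y\in U_{i,m}\ \Longrightarrow\ B(y,M_0+2m)\subset U_{i,m}.
\end{equation}

\subsection{Lower bounds on small balls}

\begin{lemma}\label{lem-depth}
If $B(y,M)\subset U_{i,m}$, then $m\ll M^2$, uniformly in $y$.
\end{lemma}

\begin{proof}
We omit $i$, and first show that $U_\infty$ contains no ball.

Let $\mathcal C\to U'$ be a smooth connected affinoid curve, and suppose that a disc of $\mathcal C$ maps to $U'_\infty$. We claim that all of $\mathcal C$ does. Take a skeleton of $\mathcal C$ containing its Shilov boundary and the Gauss point of the disc. By the maximum principle, it suffices to show that the preimage of $U'_\infty$ in the skeleton, which is closed, is also open.

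Let $\xi$ belong to this preimage. Let $\mathcal C(s)$ be the part of $\mathcal C$ which retracts to within distance $s$ of $\xi$. For small $s$, the logarithm of the norm of a function on $\mathcal C(s)$ is convex in $s$. Suppose that $\mathcal C(s)$ maps to $U'_m$. For some integer $j$ we have $|q_m-j^2|\leq p^{-w_m/4}$ at $\xi$, and $|q_m-j^2|\leq1$ on $\mathcal C(s)$. Hence $|q_m-j^2|\leq p^{-2}$ on $\mathcal C((1-8/w_m)s)$, and this set maps to $U'_{m+1}$. Since $\prod(1-8/w_m)>0$, the claim follows.

Now suppose that $B(y,M)\subset U_\infty$. Any two rigid points of a smooth connected space are joined by a chain of smooth connected curves \cite[Thm.~4.1.1]{Bk}. Join $y$ to a point $y'\in\Sigma$ inside $U'$, and apply the claim to the translates of these curves. We get $B(y',M)\subset U_\infty$. Then $p^{2m}q_m\to0$ on this ball, so $\hat q_i=0$ at $y'$ by Lemma \ref{lem-formal}. This contradicts Corollary \ref{cor-key}.

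For $y\in U_m$, let $s_m$ be the least $M\geq M_0$ with $B(y,M)\subset U_m$. Put $d_a=s_{10^{a+1}}-s_{10^a}$. Let $m=10^a$ and $y\in U_{100m}$. The function $q_m-q_m(y)$ is bounded by $1$ on $B(y,s_m)$, and by $p^{-99m}$ on $B(y,s_{100m})$. By convexity it is bounded by $p^{-18m}$ on $B(y,s_m+(s_{100m}-s_m)/5)$. This ball lies in $U_{10m}$ by Proposition \ref{prop-desc}(i). Hence $d_{a+1}\geq4d_a$.

By compactness, $U[M_0+3]$ does not meet $U_{10^{a_0}}$ for some $a_0$. Since $s_1\leq M_0+2$, we have $d_0+\dots+d_{a_0-1}\geq1$. Therefore $s_{10^a}\gg4^a$, which proves the lemma.
\end{proof}

At a point of $U[M]$, the least $m$ with $\delta_{i,m}\geq p^{-2}$ exists by Lemma \ref{lem-depth}, and $h_{i,m}$ is defined on a neighbourhood in $U$. By Proposition \ref{prop-desc}(iii), the form $dh_i:=\pm p^m\,dh_{i,m}$ does not depend on the level used to compute it.

Let $G$ be a polynomial over $\cO(U)$ in the partial derivatives of positive order of $h_1,\dots,h_r$, homogeneous in each $h_i$. Then $G^2$ is analytic near the connected set $\bigcup_MU[M]$. It therefore vanishes everywhere or nowhere on that set. In the second case we write $G\neq0$.

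\begin{proposition}\label{prop-lower}
Assume $G\neq0$. If $M\geq M_0$ is a power of $2$ and $y\in U_M$, then $|G|\geq p^{-O(M^3)}$ at $\xi(y,M)$, uniformly in $y$.
\end{proposition}

\begin{proof}
Let $v(M)=\max(1,-\log|G(\xi(y,M))|)$. For fixed $M$ this is bounded, by compactness. It suffices to prove that, for large $M$ and $y\in U_M$,
\begin{equation}\label{eq-rec}
v(4M)\leq4v(2M)+O(M^2).
\end{equation}
Put $B=B(y,M)$, $\xi_2=\xi(y,2M)$, $\xi_4=\xi(y,4M)$ and $m=\lfloor(M-M_0)/2\rfloor$. Then $B\subset U_m$. By Lemma \ref{lem-depth} and Proposition \ref{prop-desc}(i), Lemma \ref{lem-exp} applies at level $m$ at both $\xi_2$ and $\xi_4$, with $\tau=O(M^2)$. Note that $w_m/\tau\to\infty$.

Fix $i$ and $n\geq1$. Consider $\cL=\theta+\ad A_{i,m}$ on the space $\mathcal V$ of $\mathfrak{sl}_2$-valued Laurent polynomials with exponents in $[-n,n]$, using the norm $\|\cdot\|_0$. This space has dimension $6n+3$. We claim that the matrix of $\cL$ has a minor of order $6n+2$ of absolute value at least $p^{-O(\tau n)}$ at $\xi_4$.

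Write $X\in\mathcal V$ in the basis of Lemma \ref{lem-exp}(i). Its coefficients of index $|l|>2n$ have norm at most $p^{O(\tau)-w_mn}\|X\|_0$, so they do not attain its norm. For $s\geq0$, impose that the coefficients of the middle component vanish when $|l|\leq2n$ and $p^{s+1}$ divides $l$. This defines a subspace of codimension at most $1+4n/p^{s+1}$, on which $\|\cL X\|_0\geq p^{-O(\tau)-s}\|X\|_0$. Summing over $s$, we see that the $6n+2$ largest elementary divisors have total valuation $O(\tau n)$. This proves the claim.

Take the rows of this minor. Their signed maximal minors form a vector $Q_n\in\mathcal V\otimes\cO(B)$ killed by these rows. Its norm is at most $p^{O(\tau n)}$ on $B$. It is at least $p^{-O(\tau n)}$ at $\xi_4$, and hence at $\xi_2$. At both points, the horizontal section $Q$ is within $p^{O(\tau)-w_mn}$ of $\mathcal V$. By Cramer's rule it is within $p^{O(\tau n)-w_mn}$ of a multiple of $Q_n$.

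Put $g_i=\frac12\langle\tr Q_n^2\rangle\in\cO(B)$. Since $Q^2=1$, we have $\log|g_i|=O(\tau n)$ at both points. Lemma \ref{lem-exp}(ii) gives
\[\big|\partial h_{i,m}\mp g_i^{-1/2}\langle\tr(Q_n\partial A_{i,m})\rangle\big|\leq p^{-w_mn/2}\]
there, for each coordinate derivation $\partial$. Each further derivative costs at most a factor $p^{4M}$. Hence there are a fixed integer $k$ and a function $f\in\cO(B)$, of norm at most $p^{O(\tau n)}$, such that
\[\big|G^2-f/(g_1\cdots g_r)^k\big|\leq p^{-w_mn/3}\quad\text{at }\xi_2\text{ and }\xi_4.\]

Take $n=\lceil100v(2M)/w_m\rceil$. Then $f$ has valuation at most $2v(2M)+O(\tau n)$ at $\xi_2$. By convexity, its valuation at $\xi_4$ is at most $6v(2M)+O(\tau n)$. The error term is too small to matter, so $v(4M)\leq3v(2M)+O(\tau n)$. This implies \eqref{eq-rec}.
\end{proof}

\subsection{Algebraic independence}
For $n\geq1$, consider the monomials in $\mu,h_1,\dots,h_r$ of degree at most $n$ in each variable. Their generalized Wronskians are unchanged when constants are added to the $h_i$. They are therefore expressions $G$ of the kind considered above.

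\begin{proposition}\label{prop-indep}
\begin{enumerate}
\item[(i)] For each $i$, the Jacobian of $\mu$ and the $h_l$, $l\neq i$, is non-zero.
\item[(ii)] Either only finitely many sequences of digits occur on $\Sigma$, or for every $n$ one of the generalized Wronskians is non-zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y\in\Sigma$. For large $m$, we have $|h_{i,m}^2-q_{i,m}|\leq p^{-w_m/2}$ at $\xi(y,M_0+2m)$, by Lemmas \ref{lem-exp} and \ref{lem-depth}. Since $w_m$ grows exponentially, functions of norm $p^{-w_m/2+O(m)}$ at these points have Taylor coefficients at $y$ which tend to zero.

(i) If the Jacobian vanished, this remark and Lemma \ref{lem-formal} would show that the Jacobian of $\mu$ and the $\hat q_l$ vanishes. This is impossible for a system of parameters in characteristic zero.

(ii) Suppose that all the Wronskians vanish for some $n$. Let $y_0$ lie in the closure of $\Sigma$. Near $\xi(y_0,M_0)$ we have a relation
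\[P(\mu,h_{1,m_1},\dots,h_{r,m_r})=0\]
for suitable levels $m_i$, with $P$ irreducible over $\C_p$. By (i), $P$ involves each of its last $r$ variables.

Let $y\in\Sigma$ be close to $y_0$, and continue the relation along the path $M\mapsto\xi(y,M)$. By Proposition \ref{prop-desc}(iii), $h_{i,m_i}$ continues as $j_i\pm p^{m-m_i}h_{i,m}$. Here $j_i$ is an integer whose balanced digits have as sizes the digits of $y$ from level $m_i$ on. Almost all these digits vanish. Applying the first remark to the product over all signs, we obtain
\[P\big(\mu,j_1+\sqrt{\hat q_1},\dots,j_r+\sqrt{\hat q_r}\big)=0,\]
after scaling the $\hat q_i$ by constants.

By Corollary \ref{cor-key}(i), these $r+1$ elements have transcendence degree $r$, so $P$ generates their ideal of relations. By Corollary \ref{cor-key}(ii), we may change the sign of one square root. Thus $P$ is invariant up to sign under the reflection of its $i$-th exponent variable in $j_i$. Two distinct such reflections would give a translation, and $P$ would not involve that variable. So $j_i$ does not depend on $y$. Hence the digits are constant on $\Sigma$ near $y_0$, and we conclude by compactness.
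\end{proof}

\subsection{Counting labels}

\begin{lemma}\label{lem-box}
Let $\mathbf Z$ be a variety in affine $n$-space over a complete algebraically closed extension of $\Q_p$, of pure dimension $a$ and degree $\Delta$. Consider the balls of radius $\eta'$ in $\Z_p^n$ which are within $\eta'$ of $\mathbf Z$. To each one we can assign a projection to $a$ of the coordinates, so that at most $\Delta$ balls have the same projection and the same image. In particular, a ball of radius $\eta\geq\eta'$ contains $O(\Delta(\eta/\eta')^a)$ of them.
\end{lemma}

\begin{proof}
The polydisc of radius $\eta'$ meets $\mathbf Z$ in an affinoid of dimension $a$. Its reduction dominates some coordinate $a$-plane. So it contains a point above the Gauss point of the projected polydisc. That Gauss point has at most $\Delta$ preimages in $\mathbf Z$.
\end{proof}

Let $W$ be a large power of $p$. Put $L=(\log W)^4$, let $m$ be least with $w_m\geq100L$, and let $M$ be a power of $2$ between $4\log W$ and $8\log W$. Since $m\ll\log\log W$, there are $W^{o(1)}$ choices for the first $m$ digits of the $r$ connections. We fix one, and restrict $U_m$ and $\Sigma(W)$ accordingly.

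By Proposition \ref{prop-desc}(iv), there are polynomials $\mu^*,q_i^*$ of degree $W^{o(1)}$ which are within $p^{-w_m}$ of $\mu,q_{i,m}$ on $U_m$. Let $\mathbf V\to\mathbf Y$ be the cover given by $b_i^2=q_i^*$, and put
\[\ell=(\mu^*,b_1,\dots,b_r).\]
Lift each $y\in\Sigma(W)$ to $\mathbf V$. By Proposition \ref{prop-desc}(ii), we have $|\ell(y)-j|\leq p^{-L}$ for some $j=(j_0,\dots,j_r)\in\Z^{r+1}$ of size $O(W)$, with $j_0=\mu(y)$. We call $j$ the \emph{label} of $y$. A ball of radius $1/W$ contains $O(1)$ labels.

Let $V_j$ be the affinoid of $\mathbf V^{\rm an}$ over $U_m$ defined by $|\ell-j|\leq p^{-L}$. It lies over $U_{m+L}$, so Proposition \ref{prop-lower} applies to its points. If $y$ is in the image of $V_j$, then \eqref{eq-ball} shows that $\mu^*$ and the $q_i^*$ vary by at most $W^{-2}$ on $B(y,M)$. Hence
\begin{equation}\label{eq-near}
\text{every point of $B(y,M)$ has a lift with $|\ell-j|\leq1/W$.}
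\end{equation}
Moreover, at $\xi(y,M)$ we have $|b_i|\geq p^{-O(M^2)}$ and $|b_i\mp h_{i,m}|\leq p^{-L}$.

\begin{proposition}\label{prop-labels}
The number of labels is $O(W^{r-1+\epsilon})$.
\end{proposition}

\begin{proof}
In the first case of Proposition \ref{prop-indep}(ii), we have $j_1=\dots=j_r=0$ for large $W$, and there are $O(W)$ labels. So assume the second case.

Let $\Phi$ be a squarefree polynomial of degree $\Delta=W^{o(1)}$ which vanishes on $\ell(\mathbf V)$. By Lemma \ref{lem-box}, it suffices to count the images of the labels under each coordinate projection $(\lambda',\lambda'')\mapsto\lambda'$ which omits one variable $\lambda''$ occurring in $\Phi$. Write $j=(j',j'')$ accordingly. Choose $\lambda_0$ with $|\lambda_0|=p$ and $\Phi(\lambda',\lambda_0)\neq0$. Let $\mathbf Z$ be the zero locus of the product of $\Phi(\lambda',\lambda_0)$ with the leading coefficient and the discriminant of $\Phi$ in $\lambda''$.

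By Lemma \ref{lem-box}, at most $W^{r-1+o(1)}$ of the $j'$ are within $1/W$ of $\mathbf Z$. Let $\eta$ be a power of $p$ with $1/W<\eta\leq1$. Consider the $j'$ whose distance to $\mathbf Z$ lies in $(\eta/p,\eta]$, or exceeds $1/p$ if $\eta=1$. They lie in $W^{o(1)}\eta^{1-r}$ balls of radius $\eta$.

We use a theorem of Dwork, Robba, Schmidt and van der Poorten (\cite[Thm.~3]{DP}, \cite[\S4]{BiBo}). Suppose that the leading coefficient and the discriminant of an equation of degree at most $\Delta$ have no zero on a disc. The theorem says that its roots converge on the disc which is smaller by a factor $p\Delta$. Applying it on lines, we see that the roots $\psi(\lambda')$ of $\Phi$ are analytic on the polydisc of radius $\eta/(p^3\Delta)$ around $j'$. Since $\psi-\lambda_0$ has no zero there, a root which takes an integral value is bounded by $p$. For one such root we have $|j''-\psi(j')|\leq p^{-L/2}$.

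Cover these $j'$ by $W^{r\epsilon+o(1)}\eta^{1-r}$ balls of radius at most $W^{-\epsilon}\eta/(p^3\Delta)$. Fix one ball and one root. Take the $\nu=(n+1)^{r+1}$ monomials of degree at most $n$ in each variable, and evaluate them at $\nu$ of the corresponding labels. The determinant is an integer of size $O_n(W^{O(n\nu)})$. Expanding the monomials in $(\lambda',\psi(\lambda'))$ in Taylor series, we see that its valuation is at least
\[\min\big(L/2,\ c_r\epsilon\,\nu^{1+1/r}\log W\big)-O_n(1)\]
with $c_r>0$. For $n$ large in terms of $\epsilon$, the determinant must vanish. So these labels are zeros of one polynomial $P$ of bounded degree, which we scale to have Gauss norm $1$.

The product $f=\prod_{\pm}P(\mu^*,\pm b_1,\dots,\pm b_r)$ is a polynomial of degree $W^{o(1)}$ on $\mathbf Y$. If $y$ has one of our labels, then $|f(y)|\leq p^{-L}$. At $\xi(y,M)$, on the other hand, each factor has absolute value at least $p^{-O(M^3)}$. To see this, replace one column of a non-zero Wronskian by the derivatives of $P(\mu,\pm h_{1,m},\dots,\pm h_{r,m})$ and apply Proposition \ref{prop-lower}. Since $M^3=o(L)$, the absolute value of $f$ is not constant on $B(y,M)$, so $f$ has a zero there.

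By \eqref{eq-near}, $j'$ is within $1/W$ of the projection of $\ell(\{f=0\})$. This set has dimension at most $r-1$ and degree $W^{o(1)}$. Lemma \ref{lem-box} leaves $W^{o(1)}(\eta W)^{r-1}$ values of $j'$. Summing over the balls, the roots and $\eta$ gives $W^{r-1+r\epsilon+o(1)}$.
\end{proof}

Many points may share a label, so we also need to control the sets $V_j$. On $V_j$ put
\[z_0=p^{-L}(\mu-j_0),\qquad z_i=q_{i,m+L}\quad(1\leq i\leq r).\]
By Proposition \ref{prop-desc}(i), these functions are congruent modulo $p$ to the polynomials
\[z_0^*=p^{-L}(\mu^*-j_0),\qquad z_i^*=p^{-2L}(b_i-j_i)^2.\]
The functions which cut out $U_m$ in $U$ take finitely many residual values on $V_j$. Hence $(x,z)$ defines a finite map on the reduction of $V_j$. Let $e(j)$ be the dimension of the locus $z=0$ in this reduction.

\begin{proposition}\label{prop-heavy}
For $1\leq e\leq r$, at most $W^{r-1-e+o(1)}$ labels satisfy $e(j)\geq e$.
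\end{proposition}

\begin{proof}
Let $J$ be the Jacobian of $(\mu^*,q_2^*,\dots,q_r^*)$ with respect to $u$. Let $y$ be in the image of $V_j$. By Propositions \ref{prop-lower} and \ref{prop-indep}(i), the norm of $J$ on $B(y,M)$ is at least $p^{-O(M^3)}$. If $J$ has no zero on this ball, the same bound holds for $|J(y)|$. Hensel's lemma then gives, in the ball, a non-degenerate solution of
\[\mu^*=j_0,\qquad q_i^*=j_i^2\quad(2\leq i\leq r).\]
There are finitely many such solutions. So $J$ has a zero on $B(y,M)$, unless the reduction of $x(y)$ belongs to a finite set.

Assume $e(j)\geq e$, and consider the affinoid $\{J=0,\ |\ell-j|\leq1/W\}$ over $U$. By \eqref{eq-near}, the image of its reduction under $x$ has dimension at least $e$. Over an extension of $\C_p$, choose $e$ affine hyperplanes in $x$ whose coefficients have algebraically independent reductions. Their intersection meets each of these affinoids. It cuts $\{J=0\}\subset\mathbf V$ in a variety of dimension at most $r-1-e$ and degree $W^{o(1)}$. Apply Lemma \ref{lem-box} to its image under $\ell$.
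\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix a label $j$ and put $e=e(j)$. At a point with label $j$ we have $z_0=0$, and $|z_i|\leq p^{-2W}$ by Proposition \ref{prop-desc}(ii). All these points reduce to the finite set $x=z=0$.

Work over a finite extension of $\Q_p$ with integers $\cO$ and uniformizer $\varpi$. Let $S$ be the completion of $\cO(V_j)^\circ$ along this finite set. Choose $r-e$ general linear combinations $\phi_{e+1},\dots,\phi_r$ of the $z_i$, and then $e$ general linear combinations $\phi_1,\dots,\phi_e$ of $x$ and $z$. Together with $\varpi$ they form a system of parameters. So $S$ is finite and torsion free over $\cO[[\phi_1,\dots,\phi_r]]$.

The rank $\Delta$ of $S$ is the multiplicity of the ideal $(\varpi,\phi)$. This ideal does not change when $z$ is replaced by $z^*$. Hence $\Delta\leq W^{o(1)}$ by B\'ezout's theorem. Each $x_a$ satisfies a monic equation of degree $\Delta$ over $\cO[[\phi]]$.

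A function bounded by $1$ on $Y$ belongs to $p^{-O(1)}\cO\langle x\rangle$ on $U$. On the points with label $j$, it is therefore within $p^{-W}$ of the span of the monomials
\[x_1^{a_1}\cdots x_N^{a_N}\phi_1^{k_1}\cdots\phi_e^{k_e},\qquad a_i<\Delta,\quad k_i\leq2W/\gamma.\]
There are $W^{e+o(1)}$ of these. Now sum over $j$, using Proposition \ref{prop-labels} when $e(j)=0$ and Proposition \ref{prop-heavy} otherwise.
\end{proof}

\section{Application}

Let $F$ be as in Theorem \ref{thmA}. We may assume that $K_f$ is a neat principal congruence subgroup. Finitely many central characters occur, and the dimension of $\pi_f^{K_f}$ is bounded. So we fix a central character $\omega$ and count the set $\mathcal A_d$ of cuspidal representations with this central character which contribute to $S_d(K_f)$.

Choose $p\geq7$ which is prime to the level and splits completely in the corresponding narrow ray class field of $F$. Then $\omega$ is trivial at the places $v_1,\dots,v_r$ above $p$. Fix an isomorphism $\C\cong\overline{\Q}_p$. Put $G=\PGL_2(\Q_p)$ and $K=\PGL_2(\Z_p)$, with principal congruence subgroups $K_n$. Put $V_d=\Sym^{d-2}\otimes\det^{1-d/2}$.

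\subsection{Completed homology}
Let $\widetilde H_j$ be the completed homology at our tame level, formed after dividing by the centre at $p$. Its coefficients are the integers $\cO$ of a large finite extension of $\Q_p$. It is finitely generated over $\cO[[K^r]]$. It carries commuting actions of $G^r$ and of the Hecke operators $T_{\fn}$, for $\fn$ prime to $p$ and the level. We use the following known facts.

\begin{enumerate}
\item[(A)] For a set $S$ of places above $p$, one can complete only at $S$, keeping fixed level and algebraic coefficients at the other places. These groups are computed from the $\widetilde H_j$ by a Hecke equivariant Hochschild--Serre spectral sequence \cite{Em}. If $S$ is not empty, they are torsion Iwasawa modules after inverting $p$, because $F$ is not totally real; see \cite[Thm.~3.4]{CE09} and \cite[\S5]{Ma12}.

\item[(B)] There is a finite product $R_0$ of pseudo-deformation rings of $G_{\Q_p}$, with fixed determinant, such that $R=R_0^{\widehat\otimes r}$ acts functorially on the $\widetilde H_j$. The ring $\End_{G^r}(\bigoplus\widetilde H_j)$ is finite over $R$. Let $x=(x_i)$ be a point of characteristic zero with all $x_i$ absolutely irreducible. The fibre of $\widetilde H_j$ at $x$ is a sum of copies of the dual of $\widehat\bigotimes\,\Pi(x_i)$, where $\Pi$ is the $p$-adic Langlands correspondence. The same statements hold for coadmissible modules over one copy of $G$. See \cite{Pa13,PT}, and \cite[App.~B]{GN}, \cite[\S3.4]{Pan} for products.

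\item[(C)] Say that a point $x$ of $R_0$ has weight $d$ if its Sen weights are those attached to $V_d$; they differ by $d-1$. If such an $x$ is irreducible, $\Pi(x)$ has the infinitesimal character of $V_d$ \cite{Do}. A crystalline point of weight $d$ is determined by its trace of Frobenius $a(x)$. If it is irreducible, $\Hom_K(V_d,\Pi(x))$ is non-zero, and the normalized Hecke operator acts on it by $a(x)$. Conversely, the joint eigenvalues of $R_0$ and the Hecke operator on $H_s(K,-\otimes V_d)$ are pairs $(x,a(x))$ with $x$ crystalline of weight $d$. The same holds in each factor of a product. See \cite{BB,CDP,Pa15}; the converse reduces to $s=0$ because projective objects remain projective over $K$.
\end{enumerate}

The next lemma provides condition (c). Its second half is close to arguments in \cite{DPS} and \cite{Fu}.

\begin{lemma}\label{lem-count}
Fix $i$ and $d$. The support of $\bigoplus\widetilde H_j$ contains only countably many points $x$ such that every $x_l$ is absolutely irreducible of weight $d$, and $x_l$ is crystalline for $l\neq i$.
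\end{lemma}

\begin{proof}
Let $H$ be the total homology completed at $v_i$, with level $K$ and coefficients $V_d$ at the other places above $p$. Given $x$, let $j$ be least such that $x$ lies in the support of $\widetilde H_j$. Localize the spectral sequence for $H$ at $(x_i,(a(x_l))_{l\neq i})$. By (B) and (C), the term $H_0(K^{r-1},\widetilde H_j\otimes V_d^{\otimes(r-1)})$ is non-zero, and the rows below $j$ vanish. So this system of eigenvalues occurs in $H$. The Hecke operators are integral over $R_0[1/p]$, so each $x_i$ comes from finitely many $x$. It remains to show that the support of $H$ has countably many irreducible points $x_i$ of weight $d$.

Let $\widehat U_n$ be the affinoid enveloping algebra attached to $K_n$, divided by the infinitesimal character of $V_d$. It is a domain of dimension $2$, and the Iwasawa algebra of $K_n$ injects into it \cite[Thms.~4.6, 5.4]{AW14}. By (A), the module $\widehat U_n\otimes H$ has dimension at most $1$. It surjects onto any finite direct sum of the modules $\widehat U_n\otimes\Pi(x_i)^*$ for distinct closed points $x_i$. Multiplicities are additive, so only finitely many of these have dimension $1$. But each of them has dimension $1$ when $n$ is large enough \cite[\S10]{AW13}.
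\end{proof}

\begin{lemma}\label{lem-ord}
The number of $\pi\in\mathcal A_d$ which are ordinary at some $v_i$ is $O(d^{r-2})$.
\end{lemma}

\begin{proof}
Take ordinary parts at $v_i$ and complete at the other places. Hida theory (\cite{Hi}, \cite[\S6]{KT}) gives a perfect complex over $\Lambda=\Z_p[[u]]\widehat\otimes\Z_p[[K_1^{r-1}]]$. Its specializations at distinct points $u_d\in p\Z_p$ compute the ordinary part with coefficients $V_d$ at $v_i$. They have torsion homology by (A). So the homology of the complex is torsion over $\Lambda$.

A finitely generated torsion module is a quotient of a sum of modules $\Lambda/\Lambda f$ with $f\neq0$, and the kernel is again torsion. By dimension shifting, it suffices to show that the kernel of $f(u_d)$ on $V_d^{\otimes(r-1)}$ has dimension $O(d^{r-2})$ for large $d$. After dividing $f$ by a polynomial in $u$, we may assume that $f(u)\neq0$ for all $u\in p\Z_p$.

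For a fixed $u$, this bound is proved in \cite[\S3]{Fu}. The constant there depends only on two integers. The first is an $n$ such that $f(u)$ is non-zero modulo $p^n$ in the completed enveloping algebra at every infinitesimal character in $\Z_p^{r-1}$. The second is the degree of $f(u)$ modulo $p^n$. The Iwasawa algebra injects into each of these specializations \cite[\S5]{Fu}. Both integers are thus bounded independently of $u$, by compactness of $p\Z_p\times\Z_p^{r-1}$.
\end{proof}

Let $\mathbb T$ be the $R$-algebra generated by the $T_{\fn}$ on $\bigoplus\widetilde H_j$. It is finite over $R$. Let $\mathcal X$ be its generic fibre. The Hecke eigenvalues of $\pi\in\mathcal A_d$ occur in some $H_s(K^r,\widetilde H_j\otimes V_d^{\otimes r})$, so they extend to a point $x_\pi\in\mathcal X$. By (C), its $r$ local components are crystalline of weight $d$. They satisfy (a) if $\pi$ is not ordinary at any $v_i$, since $\pi_{v_i}$ is generic.

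The points $x_\pi$ lie in a compact subset of $\mathcal X$; compare \cite{Pan2}. Indeed, lift an element of the radical of $\mathbb T$ to a minimal free resolution of $\widetilde H_j$ over $\cO[[K_1^r]]$. A fixed power of the lift has entries in the maximal ideal. As $K_1$ acts trivially on the standard lattice of $V_d$ modulo $p$, the eigenvalues of this power are divisible by a uniformizer of $\cO$.

\subsection{A determinant of Hecke eigenvalues}
The valuations of such determinants were studied over $\Q$ in \cite{CE04}. To find one which is non-zero we use the almost orthogonality argument of \cite{DK}.

\begin{lemma}\label{lem-det}
Put $N_d=|\mathcal A_d|$. There are $N_d$ ideals $\fn$ such that $\det(T_{\fn}(x_\pi))_{\fn,\pi}$ is non-zero and has valuation $O(N_d\,d\log d)$.
\end{lemma}

\begin{proof}
Let $\lambda_\pi(\fn)$ be the unitarily normalized eigenvalues. All ideals are taken prime to $p$ and the level. Consider the matrix
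\[\Big(\sum_{\fn,\mathfrak m}\lambda_\pi(\fn)\overline{\lambda_{\pi'}(\fn)}\,e^{-\mathrm N(\fn\mathfrak m^2)/X}\Big)_{\pi,\pi'\in\mathcal A_d}.\]
Its diagonal entries are $\gg X^{1/2}$, by the terms with $\fn=1$. The other entries are inverse Mellin transforms of $\Gamma(s)$ times partial Rankin--Selberg $L$-functions, which are entire. Moving the contour to $\mathrm{Re}(s)=1/4$ and using the convexity bound shows that they are $O(d^{O(1)}X^{1/4})$.

Since $N_d\ll d^r$, the matrix is invertible when $X$ is a large power of $d$. It remains so after truncating to $\mathrm N\fn\leq X^2$. Thus $\det(\lambda_\pi(\fn))\neq0$ for some ideals of norm $d^{O(1)}$.

The numbers $\mathrm N\fn^{(d-1)/2}\lambda_\pi(\fn)$ are algebraic integers, all of whose conjugates have complex absolute value $d^{O(d)}$. The automorphisms of $\C$ over $\Q(\omega)$ permute these systems of eigenvalues \cite{Cl}. The square of their determinant is therefore a non-zero integer of $\Q(\omega)$, of norm $d^{O(dN_d)}$. They differ from the $T_{\fn}(x_\pi)$ by $p$-adic units which do not depend on $\pi$.
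\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Put $N=\sum_{d\leq D}N_d$. Let $\mathcal M$ be the block diagonal $N\times N$ matrix formed from the matrices of Lemma \ref{lem-det}. Its columns are indexed by the representations $\pi$. Its entries are integral, and its determinant has valuation at most $CND\log D$ for some constant $C$.

We claim that for $W\geq D$, the matrix $\mathcal M$ is within $p^{-W}$ of a matrix of rank $O(W^{r-1+\epsilon})$. By Lemma \ref{lem-ord} we may discard the $\pi$ which are ordinary at some $v_i$. Choose an affinoid in $\mathcal X$ whose interior contains the closure of the $x_\pi$. We prove the claim for the columns with $x_\pi\in Z$, by Noetherian induction on the closed analytic subset $Z$ of this affinoid. We may assume that $Z$ is irreducible of positive dimension, and that the $x_\pi$ are Zariski dense in it.

By \cite[Lem.~7.8.11]{BeCh} and resolution of singularities, there is a proper, surjective, generically finite map $Y\to Z$ with $Y$ regular and connected, on which the $r$ pseudo-characters come from families $\rho_i$. By density, their Sen polynomials agree. We may also assume that their discriminant has a square root $\mu$. This function is not constant, since each $\mathcal A_d$ is finite.

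Outside a proper closed subset of $Z$, the map has finite fibres and $d\mu$ does not vanish. That subset is handled by induction. The points above the remaining $x_\pi$ satisfy (a) and (b). They also satisfy (c), because the locus in (c) is analytic and is countable near such a point by Lemma \ref{lem-count}.

On the weights at most $D$, the characteristic function of a given weight $d$ is a Lagrange polynomial in $\mu^2$. It is bounded by $p^{O(D)}$ on $Y$. So each row of $\mathcal M$ is given by an analytic function bounded by $p^{O(D)}$. Theorem \ref{thmB}, applied to the interior of $Y$ with $W+O(D)$ in place of $W$, proves the claim.

It follows that $\det\mathcal M$ has valuation at least $(N-O(W^{r-1+\epsilon}))W$. Taking $W=2CD\log D$ gives $N\ll D^{r-1+2\epsilon}$. The second assertion of the theorem follows by splitting $d\leq D$ into dyadic ranges.
\end{proof}

\end{document}
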